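\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\ex}{\operatorname{ex}}
\newcommand\enu[1]{\smallskip\newline\makebox[8mm][l]{\rm(#1)}}

\begin{document}

\title[Equilibrium states and Furstenberg's conjecture]
{Low temperature equilibrium states of affine semigroups and Furstenberg's conjecture for distal and rigid measures}
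\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classification of low temperature KMS-states on the Toeplitz algebra of the affine semigroup over a ring of integers amounts to a form of Furstenberg's conjecture on invariant measures, which is open in the case of zero entropy. We prove that for the group of units, or of $S$-units, of rank at least $10$, the mass which an invariant measure gives to a point depends continuously on the measure. As a consequence, the conjecture holds for all distal measures, in particular for those with discrete spectrum, and for all partially rigid measures. The same is true for multiplication by ten multiplicatively independent integers on the circle. It also follows that the KMS-states of type~II span a closed face, and that each torus of states of type~I is open in the extreme boundary. The proof rests on a bound for the number of exceptional scales in a case of the Subspace Theorem which is polynomial in the dimension.
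\end{abstract}

\maketitle

\section*{Introduction}

For $\beta>2$ the extremal KMS$_\beta$-states of the Toeplitz algebra $\TT(\N\rtimes\N^\times)$ form a circle~\cite{LR}. Laca and Neshveyev~\cite{LN} identified this circle with the dual of a stabilizer group~$\Z$, and showed that the KMS$_\beta$-states with $1\le\beta\le2$ have type~III$_1$. When $\Z$ is replaced by the ring of integers $R$ of a number field, the stabilizers become the groups $I\rtimes R^*$, with $I$ an ideal~\cite{CDL,Ne}. To describe the low temperature phase one then has to find all $R^*$-invariant probability measures on the tori $\hat I$. Laca and Warren~\cite{LW} observed that, for fields which are not CM and have unit rank at least two, the expected answer is a generalized Furstenberg conjecture: every ergodic measure is the Haar measure or lives on a finite orbit.

The topological counterpart of this conjecture is a theorem of Furstenberg~\cite{F1} and Berend~\cite{Be}. Measures of positive entropy were classified by Rudolph~\cite{Ru} and Johnson~\cite{Jo} on the circle, and by Einsiedler and Lindenstrauss~\cite{EL} on tori and solenoids. Einsiedler and Fish~\cite{EFi} need no entropy assumption, but their semigroups have polynomial growth in $\N$, and so are infinitely generated. For finitely generated groups very little is known in zero entropy; see~\cite{BJ} for recent constraints on possible counterexamples. To our knowledge it was not known, in any finite rank, whether a counterexample can have discrete spectrum, or whether nonatomic invariant measures can converge to the point mass at~$0$. Our primary goal is to rule out both possibilities when the rank is at least~$10$. We do not prove the full conjecture, and our method does not reach the ranks $2,\dots,9$, so it does not cover the pair $\times2,\times3$.

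\smallskip

In Section~\ref{s1} we prove the main result. For a group $\Gamma$ of $S$-units of rank at least $10$, which is unbounded at every place of $S$, and for every $\varepsilon>0$, there is a neighbourhood $U$ of $0$ in the corresponding torus or solenoid such that
$$
\nu(U\setminus\{0\})\le\varepsilon\ \ \text{for all $\Gamma$-invariant probability measures }\nu .
$$
In particular, a limit of nonatomic invariant measures, or of measures on distinct finite orbits, is nonatomic.

\smallskip

In Section~\ref{s2} we apply this to self-joinings and show that an ergodic measure which is distal or partially rigid lives on a finite orbit. On the circle we also get a uniform gap for exponential sums over all subgroups of $(\Z/q\Z)^*$ containing the first ten primes. There is no condition on the size of the subgroup, in contrast with the equidistribution results in~\cite{BLMV}.

\smallskip

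In Section~\ref{s3} we return to KMS-states. For every number field of unit rank at least $10$, in particular for every field of degree at least $22$, we show that the states of type~I are separated from those of type~II.

\smallskip

Section~\ref{s4}, which can be read on its own, contains the Diophantine estimate behind these results. The Subspace Theorem has been applied to such actions before, to prove mixing of all orders~\cite{SW} and to bound periods from below~\cite{CRZ}. Here its qualitative form is not enough, since the mass of $U$ may be spread thinly over many scales, and we have to count the exceptional scales. The general bound of Evertse and Ferretti~\cite{EvF} is exponential in the dimension, while we need a polynomial one. We keep the plan of Schmidt's proof~\cite{Sch}: successive minima, Davenport's lemma, an auxiliary polynomial, and Roth's lemma, the last in Evertse's sharp form~\cite{Ev}. The new point is to replace Schmidt's hyperplane in an exterior power by a determinantal hypersurface in a space of matrices.

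\bigskip

\section{Invariant measures near a fixed point}\label{s1}

Let $K$ be a number field, $S$ a finite set of places containing the infinite ones, $\OO$ the ring of $S$-integers, and $K_S=\prod_{v\in S}K_v$. We normalize the absolute values so that the product formula holds; thus at a complex place $|\cdot|_v$ is the square of the usual modulus. Put
$$
\|z\|=\prod_{v\in S}|z_v|_v\ \ \text{for}\ \ z\in K_S .
$$
Then $\|a\|\ge1$ for nonzero $a\in\OO$, and $\|a\|=1$ for $a\in\OO^*$.

Fix a nonzero ideal $J\subset\OO$ and consider the compact group $X=K_S/J$. Every nonzero $a\in\OO$ defines an endomorphism of $X$ with finite kernel. Fix also a subgroup $\Gamma\subset\OO^*$ such that
\begin{equation}\label{ehyp}
\Gamma\ \text{has rank}\ r\ge10,\ \text{and for every}\ v\in S\ \text{there is}\ \gamma\in\Gamma\ \text{with}\ |\gamma|_v\ne1 .
\end{equation}
By Dirichlet's theorem this holds for $\Gamma=\OO^*$ if $|S|\ge11$. It passes to subgroups of finite index. Denote by $\MM$ the simplex of $\Gamma$-invariant Borel probability measures on $X$, with the weak$^*$ topology.

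\begin{definition}\label{dexc}
Let $M\ge2$ be an integer. A number $s\ge1$ is {\em $M$-exceptional} if for some $y\in K_S$ there are at least $2|S|M$ elements $\rho\in\OO$ such that
$$
\|y-\rho\|\le e^{-s}\ \ \text{and}\ \ e^{-Ms}\le|y_v-\rho|_v\le e^{Ms}\ \ \text{for all}\ v\in S .
$$
\end{definition}

We will show in Theorem~\ref{tdioph} that only $O(M^8\log M)$ powers of $2$ are $M$-exceptional. At all other scales, invariant measures have little mass. To make this precise, let
$$
D_s=\{z\in K_S : e^{-2s}<\|z\|\le e^{-s},\ |z_v|_v\le1\ \text{for all}\ v\},
$$
and let $\bar D_s$ be the image of $D_s$ in $X$.

\begin{lemma}\label{lshell}
There is a constant $C$ such that if $M\ge3$ and $s\ge1$ is not $M$-exceptional, then $\nu(\bar D_s)\le CM^{1-r}$ for all $\nu\in\MM$.
\end{lemma}

\bp
For $t\ge1$ let $\Gamma(t)$ be the set of $\gamma\in\Gamma$ with $\big|\log|\gamma|_v\big|\le t$ for all $v\in S$. The logarithmic embedding maps $\Gamma$, with finite kernel, onto a discrete group of rank $r$. Hence $c^{-1}t^r\le|\Gamma(t)|\le ct^r$ for a constant $c$.

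Put $Q=\Gamma((M-2)s)$. By invariance, the average over $\nu$ of the number of $\gamma\in Q$ with $\gamma x\in\bar D_s$ is $|Q|\,\nu(\bar D_s)$. So there is $y\in K_S$ such that, for at least $|Q|\,\nu(\bar D_s)$ elements $\gamma\in Q$, we have
$$
\gamma(y-\rho)\in D_s\ \ \text{for some}\ \rho\in J .
$$
Every $z\in D_s$ satisfies $e^{-2s}<|z_v|_v\le1$ for all $v$. It follows that each of these $\rho$ satisfies the inequalities in Definition~\ref{dexc}. It also follows that two elements $\gamma$ giving the same $\rho$ differ by an element of $\Gamma(2s)$. Therefore
$$
c^{-1}(M-2)^rs^r\,\nu(\bar D_s)\le 2|S|M\cdot c(2s)^r ,
$$
which proves the lemma.
\ep

\begin{lemma}\label{lleaf}
For $v\in S$ let $X_v\subset X$ be the image of $\{z\in K_S: z_v=0\}$. Then $\nu(X_v\setminus\{0\})=0$ for all $\nu\in\MM$.
\end{lemma}

\bp
The map $\{z: z_v=0\}\to X$ is continuous, equivariant and injective, because $J$ embeds into $K_v$. Hence $\nu|_{X_v}$ lifts to a finite $\Gamma$-invariant measure on $K_S$. For $w\in S$ take $\gamma\in\Gamma$ with $|\gamma|_w\ne1$. Poincar\'e recurrence for $\gamma$ shows that $z_w=0$ almost everywhere.
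\ep

For $0<\delta<1$ let $U_\delta\subset X$ be the image of the set of $z\in K_S$ with $\|z\|\le\delta$ and $|z_v|_v\le1$ for all $v$. It is a neighbourhood of $0$.

\begin{theorem}\label{tmain}
If $\Gamma$ satisfies \eqref{ehyp}, then
$$
\lim_{\delta\to0}\ \sup_{\nu\in\MM}\nu(U_\delta\setminus\{0\})=0 .
$$
\end{theorem}

\bp
Put $c_i=\sup_{\nu\in\MM}\nu(\bar D_{2^i})$ for $i\ge0$. If $\delta\le\exp(-2^k)$, then $U_\delta$ is covered by the sets $X_v$ and the sets $\bar D_{2^i}$ with $i\ge k$. By Lemma~\ref{lleaf} we get $\nu(U_\delta\setminus\{0\})\le\sum_{i\ge k}c_i$. Thus it suffices to show that $\sum_ic_i<\infty$.

For $l\ge2$ let $I_l$ be the set of $i$ such that $2^i$ is $2^l$-exceptional. By Theorem~\ref{tdioph} we have $|I_l|=O(l\,2^{8l})$. By Lemma~\ref{lshell} we have $c_i\le C2^{-l(r-1)}$ for $i\notin I_l$. In particular, $c_i=0$ if $i$ lies in none of the sets $I_l$. Grouping the remaining $i$ according to the first set containing them, we obtain
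$$
\sum_ic_i\le|I_2|+C\sum_{l\ge2}|I_{l+1}|\,2^{-l(r-1)} .
$$
The last series converges because $r-1>8$.
\ep

\begin{corollary}\label{ccont}
If $\Gamma$ satisfies \eqref{ehyp}, then:
\enu{i} for every $x\in X$ the function $\nu\mapsto\nu(\{x\})$ is continuous on $\MM$;
\enu{ii} the mass of the diagonal is a continuous function on the space of probability measures on $X\times X$ invariant under the diagonal action of $\Gamma$;
\enu{iii} the nonatomic measures form a closed face of $\MM$, and this face contains all limit points of any sequence of uniform measures on distinct finite orbits.
\end{corollary}

\bp
(i) Choose continuous functions $f_k\colon X\to[0,1]$ supported on $U_{1/k}$, with $f_k(0)=1$. By the theorem, $\int f_k\,d\nu\to\nu(\{0\})$ uniformly on $\MM$. This settles the case $x=0$. If the orbit of $x$ is infinite, then $\nu(\{x\})=0$ for all $\nu$. If it is finite, we translate by $-x$ and apply the first case to the stabilizer of $x$.

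(ii) Push the measures forward under $(x,x')\mapsto x-x'$ and apply (i).

(iii) Applying (ii) to $\nu\times\nu$ we see that $\sum_x\nu(\{x\})^2$ is continuous on $\MM$. This function vanishes exactly on the nonatomic measures, and equals $1/|O|$ on the uniform measure on a finite orbit $O$. It remains to note that there are only finitely many orbits of each size $k$, since they lie in the kernel of $\gamma^{k!}-1$ for any $\gamma\in\Gamma$ of infinite order.
\ep

\begin{remark}
Theorem~\ref{tdioph} bounds the number of exceptional scales but not their location. For this reason Theorem~\ref{tmain} comes with no rate of convergence.
\end{remark}

\bigskip

\section{Distal and partially rigid measures}\label{s2}

A measure $\mu\in\MM$ is {\em partially rigid} if there are $\alpha>0$ and a sequence $\gamma_k\to\infty$ in $\Gamma$ such that
$$
\liminf_k\mu(A\cap\gamma_k^{-1}A)\ge\alpha\mu(A)\ \ \text{for all Borel sets}\ A\subset X .
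$$
The case $\alpha=1$ is that of rigid measures.

An ergodic measure $\mu$ is {\em distal}~\cite{F2,Zi} if $(X,\mu)$ has an increasing family of factors $Y_\eta$, indexed by the ordinals up to a countable ordinal, with the following properties. The first factor $Y_0$ is trivial and the last one is $(X,\mu)$. For a limit ordinal $\eta$, the factor $Y_\eta$ is generated by the preceding ones. Finally, $Y_{\eta+1}$ is an isometric extension of $Y_\eta$, that is, a skew product $Y_\eta\times G/H$ defined by a cocycle with values in a compact metrizable group $G$, with the $G$-invariant probability measure on the fibre. Rotations of compact groups, nilsystems and their inverse limits are distal.

All these measures have zero entropy as actions of $\Gamma$, and the Haar measure belongs to neither class. So the following is what Furstenberg's conjecture predicts for them.

\begin{theorem}\label{trigid}
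Assume $\Gamma$ satisfies \eqref{ehyp}, and let $\mu\in\MM$ be ergodic. If $\mu$ is distal or partially rigid, in particular if it has discrete spectrum, then $\mu$ is the uniform measure on a finite orbit.
\end{theorem}

\bp
By ergodicity it is enough to show that $\mu$ has an atom.

Assume first that $\mu$ is partially rigid and nonatomic. Let $\nu_k\in\MM$ be the image of $\mu$ under multiplication by $\gamma_k-1$. For large $k$ this map has finite kernel, so $\nu_k(\{0\})=0$. Given $\delta$, partition $X$ into finitely many Borel sets $A$ with $A-A\subset U_\delta$. Then
$$
\liminf_k\nu_k(U_\delta)\ge\liminf_k\sum_A\mu(A\cap\gamma_k^{-1}A)\ge\alpha .
$$
For small $\delta$ this contradicts Theorem~\ref{tmain}.

\smallskip

Assume now that $\mu$ is distal. Let $E_\eta$ be the conditional expectation onto $Y_\eta$, and let $\lambda_\eta$ be the invariant measure on $X\times X$ defined by
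$$
\int f\otimes g\,d\lambda_\eta=\int E_\eta f\cdot E_\eta g\,d\mu .
$$
The last of these measures lives on the diagonal. Let $\eta$ be the least ordinal such that $\lambda_\eta$ gives positive mass to the diagonal. We claim that $\eta=0$. Since $\lambda_0=\mu\times\mu$, this will produce an atom. By Corollary~\ref{ccont}(ii), it suffices to show that for $\eta>0$ the measure $\lambda_\eta$ is a limit of invariant probability measures vanishing on the diagonal.

If $\eta$ is a limit ordinal, take $\eta_k\uparrow\eta$ with $\eta_k<\eta$. Then $\lambda_{\eta_k}\to\lambda_\eta$ by martingale convergence.

If $\eta=\zeta+1$, write $Y_\eta=Y_\zeta\times G/H$ and let $z\colon X\to G/H$ be the second coordinate. Choose a $G$-invariant metric $d$ on $G/H$, and let $m_\varepsilon>0$ be the measure of a ball of radius $\varepsilon$. The set $\{(x,x'):d(z(x),z(x'))<\varepsilon\}$ is $\Gamma$-invariant modulo $\lambda_\zeta$ and has measure $m_\varepsilon$. Let $\lambda^\varepsilon$ be the normalized restriction of $\lambda_\zeta$ to this set. It is invariant and, like $\lambda_\zeta$, vanishes on the diagonal. We have
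$$
\int f\otimes g\,d\lambda^\varepsilon=\int E_\eta f\cdot P_\varepsilon E_\eta g\,d\mu ,
$$
where $P_\varepsilon$ is the operator on $L^2(Y_\eta)$ of averaging over the balls of radius $\varepsilon$ in the fibres. As $P_\varepsilon\to1$ strongly, $\lambda^\varepsilon\to\lambda_\eta$.
\ep

Next we specialize to the circle.

\begin{corollary}
Let $a_1,\dots,a_{10}\ge2$ be multiplicatively independent integers, and consider the probability measures $\mu$ on $\R/\Z$ invariant under multiplication by all $a_i$. Then:
\enu{i} $\sup_\mu\mu([-\delta,\delta]\setminus\{0\})\to0$ as $\delta\to0$;
\enu{ii} if $\mu$ is ergodic and its natural extension is distal or partially rigid, then $\mu$ is supported on a finite set of rational points.
\smallskip\newline
Furthermore, there is an absolute constant $c>0$ such that if $H$ is a subgroup of $(\Z/q\Z)^*$ containing the first ten primes and $b\not\equiv0\pmod q$, then
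$$
\Big|\sum_{h\in H}e^{2\pi ibh/q}\Big|\le(1-c)|H| .
$$
\end{corollary}

\bp
Take $K=\Q$, let $S$ consist of $\infty$ and the primes dividing $a=a_1\cdots a_{10}$, let $J=\OO=\Z[1/a]$, and let $\Gamma$ be generated by the $a_i$. Then \eqref{ehyp} holds. The quotient of $X$ by $\prod_{p|a}\Z_p$ is $\R/\Z$, and the natural extension of $\mu$ is the unique measure in $\MM$ lifting~$\mu$. The preimage of $[-\delta,\delta]$ is contained in $U_\delta$. So (i) and (ii) follow from Theorems~\ref{tmain} and~\ref{trigid}.

For the last claim let the $a_i$ be the first ten primes, and let $\mu$ be the uniform measure on $bH/q$. This set has at least two points, as $2x\ne x$ for $x\ne0$. Hence the image $\nu$ of $\mu\times\mu$ under subtraction is an invariant measure with $\nu(\{0\})\le1/2$. By (i), $\nu([-\delta,\delta])\le3/4$ for an absolute constant $0<\delta<1/2$. Therefore $|\hat\mu(1)|^2=\hat\nu(1)\le1-(1-\cos2\pi\delta)/4$.
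\ep

\bigskip

\section{The low temperature phase revisited}\label{s3}

Let $R$ be the ring of integers of $K$. The Toeplitz algebra $\TT(R\rtimes R^\times)$ is generated by the isometries $T_{(b,a)}$ of the left regular representation, and carries the dynamics $\sigma_t(T_{(b,a)})=|R/aR|^{it}T_{(b,a)}$. Choose an ideal $I_\kappa$ in each ideal class $\kappa$. We use the following known facts.

For $\beta>2$ the simplex of $\sigma$-KMS$_\beta$-states is affinely homeomorphic to the simplex of tracial states on $\bigoplus_\kappa C^*(I_\kappa\rtimes R^*)$, see~\cite{CDL,Ne}. Restricting the trace to $\bigoplus_\kappa C^*(I_\kappa)$, we get a continuous affine map $\varphi\mapsto\mu_\varphi$ from the KMS$_\beta$-states onto the $R^*$-invariant probability measures on $\bigsqcup_\kappa\hat I_\kappa$. If $\varphi$ is extremal, then $\mu_\varphi$ is ergodic. The extremal states over a given ergodic measure are parametrized by the characters of its stabilizer, which is constant almost everywhere~\cite{LW}. They are of type~I if the measure lives on a finite orbit, and of type~II otherwise~\cite{BLT}. Thus every finite orbit contributes a finite union of tori of states of type~I. These tori take the place of the circle in~\cite{LR,LN}.

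\begin{theorem}
Assume $K$ has unit rank at least $10$, and let $\beta>2$. For the system $(\TT(R\rtimes R^\times),\sigma)$ we have:
\enu{i} the extremal KMS$_\beta$-states over any given finite orbit form an open and closed subset of the set of all extremal KMS$_\beta$-states;
\enu{ii} the KMS$_\beta$-states $\varphi$ such that $\mu_\varphi$ is nonatomic form a closed face, whose extreme points are the extremal states of type~II;
\enu{iii} this face contains all limit points of any sequence of extremal states over distinct finite orbits;
\enu{iv} if $\varphi$ is extremal of type~II, then $\mu_\varphi$ is neither distal nor partially rigid.
\smallskip\newline
In particular, the extremal KMS$_\beta$-states are not dense in the simplex of all KMS$_\beta$-states.
\end{theorem}

\bp
Let $S$ be the set of infinite places and $\Gamma=R^*$, so that \eqref{ehyp} holds. The trace form identifies $\hat I_\kappa$ with the quotient of $K_S$ by a fractional ideal. After rescaling, this is a space $X$ as in Section~\ref{s1}. The bound in Theorem~\ref{tmain} holds a fortiori for invariant measures of mass at most one, so Corollary~\ref{ccont} applies to measures on $\bigsqcup_\kappa\hat I_\kappa$.

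For a finite orbit $O$, the affine function $\varphi\mapsto\mu_\varphi(O)$ is therefore continuous. On extremal states it takes only the values $0$ and $1$, and it takes both. This proves (i) and the last claim. Parts (ii) and (iii) follow from Corollary~\ref{ccont}(iii), and part (iv) from Theorem~\ref{trigid}.
\ep

\begin{remark}
Some assumption on the rank is necessary. For a real quadratic field, the measures on finite orbits are dense among all invariant measures on $\hat R$, by Sigmund's theorem~\cite{Si}. So in this case Theorem~\ref{tmain} fails.
\end{remark}

\bigskip

\section{Counting exceptional scales}\label{s4}

In this section only $K$, $S$ and Definition~\ref{dexc} play a role. The constants $C$, $C_0$, $C_1$ and those implied by $O(\cdot)$ depend only on $K$ and $S$. We write $h$ for the absolute logarithmic height, and we fix an infinite place $v_0$.

\begin{theorem}\label{tdioph}
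For every integer $M\ge2$, the number of $i\ge0$ such that $2^i$ is $M$-exceptional is $O(M^8\log M)$.
\end{theorem}

We first extract from one exceptional scale a subspace which has large height and is unusually close to a coordinate subspace.

\begin{lemma}\label{lone}
There is $C$ with the following property. If $s\ge CM$ is $M$-exceptional, then there exist integers $1\le p<n<2|S|M$, a matrix $g\in\operatorname{Mat}_n(\OO)$ with $\det g\ne0$, matrices $L_v\in\operatorname{GL}_n(\Z)$ and real numbers $w_{v,a}$ $(v\in S$, $1\le a\le n)$ such that:
\enu{i} the entries of $L_v$ and $L_v^{-1}$ are $0,\pm1$;
\enu{ii} $w_{v,a}=O(Ms)$ and $\sum_{v,a}w_{v,a}\le Cn$;
\enu{iii} $\log|(L_vg)_{ab}|_v\le w_{v,a}+O(M^2)$ for all $v,a,b$, and
$$
\log|(L_{v_0}g)_{ab}|_{v_0}\le w_{v_0,a}-\frac{s}{5n}+O(M^2)\ \ \text{for}\ \ b\le p<a;
$$
{\rm(iv)}\ \ the minors $\omega$ and $\omega'$ of the first $p$ columns of $g$, taken on the rows $1,\dots,p$ and on the rows $1,\dots,p-1,p+1$, are nonzero, and $\tau=\omega'/\omega$ satisfies $h(\tau)\ge s/(CM)$.
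\end{lemma}

\bp
Take $y$ and a set $E$ of exactly $2|S|M$ elements $\rho$ as in Definition~\ref{dexc}. We proceed in four steps.

\smallskip

{\em Step 1. A minimal subset.} For $a\in E$ and nonempty $A\subset E$ put
$$
f_v(a)=-\log|y_v-a|_v,\qquad \phi(A)=\sum_{v\in S}\max_{a\in A}f_v(a),
$$
$$
\ex(A)=\sum_{a\in A}\phi(\{a\})-\phi(A)-(|A|-1)\frac s2 .
$$
We have $\phi(\{a\})\ge s$ and $\phi(E)\le|S|Ms$, so $\ex(E)>0$. On singletons $\ex$ vanishes. Fix a minimal subset $A$ with $\ex(A)>0$, and let $n=|A|-1\ge1$. By minimality, for every partition of $A$ into nonempty sets $A_0,\dots,A_p$ with $p\ge1$ we have
\begin{equation}\label{epart}
\sum_{i=0}^p\phi(A_i)-\phi(A)=\frac{ps}2+\ex(A)-\sum_{i=0}^p\ex(A_i)\ge\frac{ps}2 .
\end{equation}

\smallskip

{\em Step 2. Successive minima.} Let $\mathbf1\in K^A$ be the constant vector, let $V=K^A/K\mathbf1$, and let $\Lambda\cong\OO^n$ be the image of $\OO^A$ in $V$. For each $v$ choose $a_v\in A$ at which $f_v$ is maximal. The forms $x_a-x_{a_v}$, $a\ne a_v$, are a basis of the dual of $\Lambda$. Put
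$$
\|x\|_v=\max_{a\ne a_v}e^{f_v(a)}|x_a-x_{a_v}|_v,\qquad \Phi=\sum_{v\in S}\sum_{a\ne a_v}f_v(a).
$$
By \eqref{epart}, applied to the partition into singletons, $\Phi\ge ns/2$.

Let $\lambda_b$ be the least number such that $\Lambda$ contains $b$ linearly independent vectors $x$ with $\sum_v\log\|x\|_v\le\lambda_b$. Choose linearly independent vectors $g_1,\dots,g_n\in\Lambda$ attaining $\lambda_1\le\dots\le\lambda_n$. Multiplying them by $S$-units we may assume that
\begin{equation}\label{eunits}
\|g_b\|_v\le1\ \ \text{for}\ v\ne v_0,\qquad \log\|g_b\|_{v_0}\le\lambda_b+O(1).
\end{equation}
Since $|f_v|\le Ms$, the coordinate vectors give an upper bound for $\lambda_b$ and the product formula gives a lower bound, so that $\lambda_b=O(Ms)$. We also have
\begin{equation}\label{emink}
\Phi-O(n\log n)\le\lambda_1+\dots+\lambda_n\le\Phi+O(n).
\end{equation}
The first inequality is the product formula for $\det(g_1,\dots,g_n)$. The second is the adelic form of Minkowski's second theorem~\cite{BV}, which bounds the product of the successive minima of an adelic convex body, raised to the power $[K:\Q]$, by $2^{n[K:\Q]}$ divided by its volume. For the body defined by $\Lambda$ and the conditions $\|x\|_v<1$, the volume is $e^{-\Phi+O(n)}$.

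The vector $x=(a)_{a\in A}$ is nonzero in $\Lambda$ and satisfies $\|x\|_v\le4$ for all $v$. So $\lambda_1$ is bounded above by a constant. On the other hand, $\lambda_n>s/4$ by \eqref{emink}, if $C$ is large. Hence the gaps $\lambda_{b+1}-\lambda_b$ with $\lambda_b\le s/4$ add up to at least $s/5$, and there is $p$ with $1\le p<n$ such that
\begin{equation}\label{egap}
\lambda_p\le\frac s4,\qquad\lambda_{p+1}-\lambda_p\ge\frac s{5n}.
\end{equation}

\smallskip

{\em Step 3. The height.} Let $W\subset K^A$ be the span of $\mathbf1$ and of lifts of $g_1,\dots,g_p$. The coordinate functionals $x_a$ are nonzero on $W$ and span $W^*$. Choose a flag $0=F_{-1}\subset F_0\subset\dots\subset F_p=W^*$, with $\dim F_i=i+1$ and each $F_i$ spanned by coordinate functionals. The sets $A_i=\{a:x_a\in F_i\setminus F_{i-1}\}$ form a partition of $A$. Call $B\subset A$ a transversal if it contains exactly one element of each $A_i$. For every transversal $B$, the minor $\omega_B\in\OO$ of the matrix $(\mathbf1,g_1,\dots,g_p)$ on the rows $B$ is nonzero.

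For $v\in S$ let $B_v\ni a_v$ be a transversal which maximizes $f_v$ on each $A_i$. Subtracting the row $a_v$ from the other rows, we get
$$
\log|\omega_{B_v}|_v\le\sum_{b\le p}\log\|g_b\|_v-\sum_{a\in B_v\setminus\{a_v\}}f_v(a)+O(p\log p).
$$
Summing over $v$ and using \eqref{epart} and \eqref{egap}, we obtain
$$
\sum_{v\in S}\log|\omega_{B_v}|_v\le\frac{ps}4-\frac{ps}2+O(p\log p)\le-\frac s5 .
$$
Since $\sum_{v\in S}\log|\omega_{B_{v_0}}|_v\ge0$, there is $v$ with $\log|\omega_{B_{v_0}}/\omega_{B_v}|_v\ge s/(5|S|)$. We can pass from $B_{v_0}$ to $B_v$ through transversals by at most $p+1\le n$ exchanges of one element. Hence there are transversals $B$ and $B'$, differing in one element, such that $h(\omega_{B'}/\omega_B)\ge s/(CM)$.

Take $a_0\in B\cap B'$ and identify $\Lambda$ with $\OO^n$ using the forms $x_a-x_{a_0}$. Number them so that $B\setminus\{a_0\}=\{1,\dots,p\}$ and $B'\setminus\{a_0\}=\{1,\dots,p-1,p+1\}$. Then the matrix with columns $g_b$ satisfies (iv). Let $L_v$ be the matrix whose rows are the forms $x_a-x_{a_v}$. Then (i) holds.

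\smallskip

{\em Step 4. Davenport's lemma.} We follow the classical argument, keeping track of the constants. Rescale the rows of $L_{v_0}$ to forms $\ell_a$ over $K_{v_0}$ such that $\|x\|_{v_0}=\max_a|\ell_a(x)|_{v_0}$. Let $V_b$ be the span of $g_1,\dots,g_b$ over $K_{v_0}$.

For $b=n-1,\dots,1$ in turn, the $b+1$ forms not yet numbered satisfy a single linear relation on $V_b$. Give the number $b+1$ to a form with the largest coefficient in this relation, and give the number $1$ to the last remaining form. Order the rows of $L_{v_0}$ accordingly. Then $\ell_1,\dots,\ell_b$ is a basis of $V_b^*$, and
$$
\|x\|_{v_0}\le e^{O(n)}\max_{a\le b}|\ell_a(x)|_{v_0}\ \ \text{for}\ \ x\in V_b .
$$
Therefore there is $z_b\in V_{b-1}$ such that $\ell_a(g_b+z_b)=0$ for $a<b$ and $\|g_b+z_b\|_{v_0}\le e^{\lambda_b+O(n)}$.

Put $g'_1=g_1$. Once $g_1',\dots,g_{b-1}'$ are defined, write $z_b=\sum_{i<b}z_{bi}g'_i$. Choose algebraic integers $\xi_{bi}\in K$ such that $|\xi_{bi}-z_{bi}|_{v_0}$ and $|\xi_{bi}|_v$, $v\ne v_0$, are $O(1)$. This is possible since the integers form a lattice in $K\otimes\R$. Put
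$$
g'_b=g_b+\sum_{i<b}\xi_{bi}g'_i=(g_b+z_b)+\sum_{i<b}(\xi_{bi}-z_{bi})g_i' .
$$
Each step of this recursion costs a factor $O(n^2)$. Together with \eqref{eunits} this gives
$$
\log|\ell_a(g'_b)|_{v_0}\le\min(\lambda_a,\lambda_b)+O(n\log n),\qquad\log\|g'_b\|_v\le O(n\log n)\ \ \text{for}\ v\ne v_0 .
$$
Let $g$ be the matrix with columns $g'_b$. The minors in (iv) have not changed. If the row $a$ of $L_v$ is the form $x_{a'}-x_{a_v}$, put $w_{v,a}=-f_v(a')$ for $v\ne v_0$, and $w_{v,a}=\lambda_a-f_v(a')$ for $v=v_0$. Then (ii) follows from \eqref{emink}, and (iii) from \eqref{egap}.
\ep

We now combine many scales. Put $m=C_0M^8$, where $C_0$ is a large integer to be chosen. It suffices to show that there are no $M$-exceptional integers $s_1,\dots,s_m$ with
\begin{equation}\label{escales}
s_1\ge m^{4m},\qquad s_{j+1}\ge4m^3s_j .
\end{equation}
Indeed, any set of more than $Cm\log m$ powers of $2$ contains such a sequence. Assume that these $s_j$ exist. Apply Lemma~\ref{lone} to each of them, and mark the resulting objects by the index $j$. Put
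$$
q_j=n_j-p_j,\qquad N_j=n_jq_j=O(M^2),\qquad\Sigma=\sum_j\frac1{N_j}\ge\frac{C_0M^6}{4|S|^2}.
$$
Fix a positive integer $T$ divisible by all the numbers $2q_jN_js_j$, and let $d_j=T/s_j$. Note that $\sum_jd_j\le2d_1$.

Let $x_j$ be an $n_j\times q_j$ matrix of variables. Denote by $\mathcal F$ the space of rational polynomials in $x_1,\dots,x_m$ which are homogeneous of degree $d_j$ in $x_j$ for every $j$. For $v\in S$, a {\em $v$-monomial} is a monomial in the entries of the matrices $L_{j,v}x_j$. We give the entries in the row $a$ of $L_{j,v}x_j$ the weight $w_{j,v,a}$, and we define the weight of a $v$-monomial additively. Let $\Delta_j$ be the determinant of the last $q_j$ rows of $L_{j,v_0}x_j$. All its terms have the same weight. Finally, put
$$
\bar w_v=\sum_j\frac{d_j}{n_j}\sum_aw_{j,v,a},\qquad\Theta=\frac T{40}\sum_j\frac1{N_j^2}.
$$

\begin{lemma}\label{laux}
There is a nonzero $F\in\mathcal F$ with the following properties.
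\enu{i} For every $v\ne v_0$, the polynomial $F$ is an integral combination of $v$-monomials of weight at most $\bar w_v+CMT\sqrt\Sigma$.
\enu{ii} The polynomial $F$ is an integral combination of products $\Delta_1^{t_1}\cdots\Delta_m^{t_m}\mathfrak m$, with $\mathfrak m$ a $v_0$-monomial, which have weight at most $\bar w_{v_0}+CMT\sqrt\Sigma$ and satisfy $\sum_jt_js_j/(5n_j)\ge\Theta$.
\enu{iii} In each of these expansions, and in the expansion in the entries of $x_1,\dots,x_m$, the sum of the moduli of the coefficients is at most $e^{Cd_1\log M}$.
\end{lemma}

\bp
Choose a monomial of degree $d\ge N$ in $N$ variables uniformly at random. If the weights of the variables have mean $\bar w$ and variance $\sigma^2$, then the weight of the monomial has mean $d\bar w$ and variance $d(d+N)\sigma^2/(N+1)\le2d^2\sigma^2/N$. Hence the weight of a random $v$-monomial in $\mathcal F$ has mean $\bar w_v$ and variance $O(M^2T^2\Sigma)$. By Chebyshev's inequality, for a suitable $C$ the proportion of $v$-monomials violating the weight bound is at most $1/(12|S|)$.

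Let $\delta_j$ be the leading monomial of $\Delta_j$ in a lexicographic order. Every $v_0$-monomial in $\mathcal F$ can be written uniquely as $\delta_1^{t_1}\cdots\delta_m^{t_m}\mathfrak m$ with $\mathfrak m$ divisible by no $\delta_j$. Replacing each $\delta_j$ by $\Delta_j$ we obtain, by triangularity, a new basis of $\mathcal F$ with the same weights.

For a random element of this basis the exponents $t_j$ are independent. Omitting the index $j$, the probability that $t\ge t_0:=d/(2qN)$ equals
$$
\prod_{i=1}^{N-1}\frac{d-qt_0+i}{d+i}\ge\Big(1-\frac1{2N}\Big)^{N-1}\ge\frac12 .
$$
When this happens, $ts/(5n)\ge T/(10N^2)$. Apply Markov's inequality to the sum of $T/(10N_j^2)$ over those $j$ for which it does not happen. We find that $\sum_jt_js_j/(5n_j)\ge\Theta$ with probability at least $1/3$. Thus at least a quarter of the basis elements are allowed in (ii).

We look for $F$ as an integral combination of these elements. Condition (i) imposes at most $(\dim\mathcal F)/12$ linear equations. By Lemma~\ref{lone}(i), when a basis element is expanded in any of our coordinate systems, the coefficients are integers and their moduli add up to at most $e^{O(d_1\log M)}$. Also $\dim\mathcal F\le\prod_jN_j^{d_j}\le e^{O(d_1\log M)}$. Since there are at least twice as many unknowns as equations, Siegel's lemma gives a nonzero solution satisfying (iii).
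\ep

Let $\Psi_j(x_j)$ be the determinant of the $n_j\times n_j$ matrix formed by the first $p_j$ columns of $g_j$ and the columns of $x_j$. Denote by $u_j$ the entry of $x_j$ in the position $(p_j+1,1)$. For $\mathbf i=(i_1,\dots,i_m)$ put $\partial^{\mathbf i}=\prod_j\frac1{i_j!}(\partial/\partial u_j)^{i_j}$.

\begin{lemma}\label{lvanish}
If $C_0$ is large enough and $\sum_ji_j/d_j\le1$, then $\partial^{\mathbf i}F$ vanishes on the set $\Psi_1=\dots=\Psi_m=0$.
\end{lemma}

\bp
We omit the index $j$ when working with a single scale. Let $P$, $Q$ and $Q'$ be matrices of new variables, of sizes $p\times q$, $q\times(q-1)$ and $(q-1)\times q$. The hypersurface $\Psi=0$ consists of the matrices $g\binom{P}{QQ'}$; for $q=1$ we understand $QQ'$ as $0$. Let $e$ be the matrix unit in the position $(p+1,1)$, let $\xi$ be one more variable, and put
$$
\tilde x=g\binom{P}{QQ'}+\xi e .
$$
The polynomial $\tilde F=F(\tilde x_1,\dots,\tilde x_m)$ has coefficients in $\OO$. We have to show that the coefficient $\alpha$ of any term with exponents $i_1,\dots,i_m$ in $\xi_1,\dots,\xi_m$ is zero.

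For $v\in S$ we measure polynomials in the new variables as follows. The entries of $P_j,Q_j,Q'_j$ have size $1$, and $\xi_j$ has size $e^{-C_1Ms_j}$. Here $C_1$ is such that $-C_1Ms_j\le w_{j,v,a}-s_j$ for all $j,v,a$. The size of a term is the product of $|\cdot|_v$ of its coefficient and of the sizes of its variables, counted with multiplicity. For finite $v$, let $|G|_v$ be the largest size of a term of $G$. For infinite $v$, with $k=[K_v:\R]$, let $|G|_v^{1/k}$ be the sum of the $k$-th roots of the sizes. In both cases $|\cdot|_v$ is submultiplicative, and
$$
\Big|\sum_lc_lG_l\Big|_v\le\Big(\sum_l|c_l|\Big)^2\max_l|G_l|_v\ \ \text{for integers}\ c_l .
$$

By Lemma~\ref{lone}(iii), every entry $G$ in the row $a$ of $L_v\tilde x$ satisfies
\begin{equation}\label{eentry}
\log|G|_v\le w_{v,a}+O(M^2).
\end{equation}
The determinant $\Delta$ satisfies a better bound. Let $g''$ be the lower right $q\times q$ block of $L_{v_0}g$. The last $q$ rows of $L_{v_0}\tilde x$ form a matrix $g''QQ'+Z$, where the entries of $Z$ satisfy \eqref{eentry} with $w_{v_0,a}$ replaced by $w_{v_0,a}-s/(5n)$. Expand the determinant by multilinearity in the rows. Since $\det(g''QQ')=0$, each remaining term contains a row of $Z$. Therefore
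\begin{equation}\label{edelta}
\log|\Delta(\tilde x)|_{v_0}\le\sum_{a>p}w_{v_0,a}-\frac s{5n}+O(qM^2).
\end{equation}

Combining \eqref{eentry} and \eqref{edelta} with Lemma~\ref{laux}, we get
$$
\log|\tilde F|_v\le\bar w_v+O(MT\sqrt\Sigma)+O(M^2d_1)\ \ \text{for all}\ v\in S,
$$
and for $v=v_0$ we may subtract $\Theta$ from the right hand side. Since $\sum_ji_js_j\le T$, we have $\log|\alpha|_v\le\log|\tilde F|_v+C_1MT$. By Lemma~\ref{lone}(ii), $\sum_v\bar w_v\le O(d_1)$. Moreover, $M^2d_1\le T$ and $\Sigma\ge1$. As $\Theta\ge T\Sigma/(160|S|^2M^2)$, we conclude that
$$
\sum_{v\in S}\log|\alpha|_v\le T\sqrt\Sigma\,\Big(O(M)-\frac{\sqrt\Sigma}{160|S|^2M^2}\Big).
$$
The right hand side is negative for large $C_0$, because $\sqrt\Sigma\ge\sqrt{C_0}M^3/(2|S|)$. Since $\alpha\in\OO$, it follows that $\alpha=0$.
\ep

The last ingredient is the following consequence of Evertse's version of Roth's lemma \cite[Theorem~3]{Ev}. We have taken $\varepsilon=1$ there and weakened the constants.

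\begin{lemma}\label{lroth}
Let $m\ge2$ and $d_j\ge4m^3d_{j+1}$ for $j<m$. Let $G\in\Z[u_1,\dots,u_m]$ be a nonzero polynomial of degree at most $d_j$ in $u_j$, with coefficients of modulus at most $e^b$. Assume that $\tau_1,\dots,\tau_m$ are algebraic numbers such that
$$
d_jh(\tau_j)>(4m^3)^m(d_1+\dots+d_m+b)\ \ \text{for all}\ j .
$$
Then $\partial^{\mathbf i}G(\tau_1,\dots,\tau_m)\ne0$ for some $\mathbf i$ with $\sum_ji_j/d_j\le1$.
\end{lemma}

\bp[Proof of Theorem~\ref{tdioph}]
We restrict $F$ to a line at each scale. Besides $u_j$, single out in $x_j$ the entry $u'_j$ in the position $(p_j,1)$ and the entries $z_{j,l}$ in the positions $(p_j+l,l)$, $2\le l\le q_j$. Denote by $\eta$ the collection of all remaining entries of $x_1,\dots,x_m$. The polynomial $\Psi_j$ has degree one in $u_j$, and
$$
\Psi_j|_{\eta=0}=z_{j,2}\cdots z_{j,q_j}(\omega_ju_j-\omega'_ju'_j).
$$
Hence the equation $\Psi_j=0$ can be solved for $u_j$. The solution is a power series in $\eta$ with coefficients in $K(u',z)$, and its constant term is $\tau_ju_j'$.

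Write $F=\sum_{\mathbf e}\eta^{\mathbf e}F_{\mathbf e}(u,u',z)$, and choose $\mathbf e$ of least total degree such that $F_{\mathbf e}\ne0$. Substitute the above series into $\partial^{\mathbf i}F$, where $\sum_ji_j/d_j\le1$. By Lemma~\ref{lvanish} the result is zero. Looking at the coefficient of $\eta^{\mathbf e}$, we see that
$$
(\partial^{\mathbf i}F_{\mathbf e})(\tau_1u_1',\dots,\tau_mu_m',u',z)=0 .
$$
The polynomial $F_{\mathbf e}$ is homogeneous in each group of variables $(u_j,u'_j,z_j)$, so putting all $u'_j=1$ does not merge any of its terms. Do so, and let $G(u_1,\dots,u_m)$ be a nonzero coefficient of the result, viewed as a polynomial in $z$. Then $G$ has degree at most $d_j$ in $u_j$, its coefficients are among those of $F$, and
$$
\partial^{\mathbf i}G(\tau_1,\dots,\tau_m)=0\ \ \text{whenever}\ \ \sum_ji_j/d_j\le1 .
$$

By Lemma~\ref{lone}(iv) we have $d_jh(\tau_j)\ge T/(CM)$. By Lemma~\ref{laux}(iii) and \eqref{escales}, we can take $b$ such that
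$$
(4m^3)^m(d_1+\dots+d_m+b)=O\big((4m^3)^m\,Ts_1^{-1}\log M\big)=O\big((4/m)^m\,T\log M\big).
$$
This is smaller than $T/(CM)$ when $C_0$ is large, and we get a contradiction with Lemma~\ref{lroth}. Hence no sequence \eqref{escales} of $M$-exceptional integers exists, and the number of $M$-exceptional powers of $2$ is $O(m\log m)=O(M^8\log M)$.
\ep

\begin{remark}
The rank enters only through the inequality $8<r-1$ in the proof of Theorem~\ref{tmain}. A bound $O(M^\theta)$ in Theorem~\ref{tdioph} would give all results of Sections~\ref{s1}--\ref{s3} for $r>\theta+1$. To reach $\times2,\times3$ in this way one would need $\theta<1$.
\end{remark}

\bigskip

\end{document}
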